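\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bs}{\boldsymbol}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
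\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Nondivergence for arbitrary discrete subgroups]{Nondivergence on quotients of Lie groups by arbitrary discrete subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real Lie group and $\Gamma$ any discrete subgroup. We prove that the quantitative nondivergence theorem of Dani and Kleinbock--Margulis holds on $G/\Gamma$, with compact sets replaced by thick parts and with constants independent of $\Gamma$. This settles Ratner's conjecture that unipotent orbits never diverge. It also extends her orbit closure theorem to every orbit that has a uniform neighborhood of finite volume.

When $G$ is semisimple, we characterize the $\R$-isotropic algebraic subgroups all of whose orbits, in all quotients, meet a fixed thick part. As an application, the number of closed orbits of volume at most $T$ of a semisimple subgroup with finite centralizer and no compact factors is at most $C\vol(G/\Gamma)T^D$, where $C$ and $D$ do not depend on the lattice $\Gamma$.
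\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $G$ be a real Lie group, $\Gamma$ a discrete subgroup and $X=G/\Gamma$. When $\Gamma$ is a lattice, unipotent trajectories in $X$ do not escape to infinity. This was discovered by Margulis \cite{Ma} for the space of lattices, strengthened and extended by Dani \cite{Da} and Dani--Margulis \cite{DM91}, and given a polynomial rate by Kleinbock and Margulis \cite{KM}. It is one of the inputs to Ratner's orbit closure theorem \cite{R91b}.

When $X$ has infinite volume, a unipotent orbit may leave every compact set. One can still ask whether the injectivity radius can tend to zero along it. The following notion is due to Ratner \cite[p.~230]{R90}. For lattices it agrees with the usual one.

\begin{definition}
The orbit of $x=g\Gamma$ under $h\in G$ is \emph{divergent} if there are $\gamma_j\in\Gamma\setminus\{e\}$ with $(h^jg)\gamma_j(h^jg)^{-1}\to e$ as $j\to\infty$.
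\end{definition}

The next conjecture goes back to the same paper; see \cite[Conjecture 1.1]{BZ}.

\begin{conjecture}\label{conj}
An $\Ad$-unipotent element of $G$ has no divergent orbit in $G/\Gamma$, whatever the discrete subgroup $\Gamma$.
\end{conjecture}

There is a companion problem for larger subgroups. Following H.~Zhang and R.~Zhang \cite{ZZ2}, the action of $H<G$ on a finite volume quotient is \emph{uniformly non-divergent} if one compact set meets all $H$-orbits. For general $\Gamma$ the natural substitute for a compact set is a thick part, and then the requirement can also be made uniform in $\Gamma$.

\begin{question}\label{ques}
For which $H$ does every $H$-orbit, in every quotient $G/\Gamma$, contain a point where the injectivity radius is bounded below?
\end{question}

Earlier results are of three kinds.
\begin{itemize}
\item[1.] For arithmetic lattices one works with an integral structure on a representation of $G$. Besides the papers above, uniform nondivergence was proved for maximal split tori by Tomanov and Weiss \cite{TW}, and characterized for reductive groups in \cite{ZZ1,ZZ2}. Dani's theorem for general lattices passes through the arithmeticity theorem.
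\item[2.] Buenger and Zheng \cite{BZ} proved Conjecture \ref{conj}, with quantitative refinements, for semisimple groups of real rank one and for their products, under torsion-freeness assumptions on $\Gamma$.
\item[3.] For $H=G$ semisimple without compact factors, Question \ref{ques} is answered by the Kazhdan--Margulis theorem \cite{KaM}. Gelander, Levit and Margulis \cite{GLM} made this quantitative, using a random walk on the whole of $G$.
\end{itemize}
In this paper we prove Conjecture \ref{conj} for all Lie groups and all discrete subgroups, with a polynomial rate that is uniform in $\Gamma$. We then answer Question \ref{ques} for the $\R$-isotropic algebraic subgroups of semisimple groups.

\subsection{Notations}\label{sec:notation}
The following conventions are in force throughout.
\begin{itemize}
\item $\g$ is the Lie algebra of $G$, and $n=\dim G\geq1$. We fix a Euclidean norm on $\g$ and use the induced norms on $\bigwedge^k\g$, on which $G$ acts through $\Ad$.
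\item We multiply the norm by a large constant so that the following hold. The map $\exp$ is injective on the closed ball of radius $3$. For $\norm Y,\norm{Y'}\leq1$ we have $\norm{[Y,Y']}\leq\norm Y\norm{Y'}$, the Baker--Campbell--Hausdorff series of $Y,Y'$ converges to a vector of norm at most $3$, and
\begin{equation}\label{eq:comm}
\exp Y\exp Y'\exp(-Y)\exp(-Y')=\exp Z,\qquad \norm Z\leq\tfrac12\norm Y\norm{Y'}.
\end{equation}
We require this both in $G$ and in the simply connected group $\widetilde G$ with Lie algebra $\g$.
\item For $x=g\Gamma$ put $\Lambda_x=\exp^{-1}(g\Gamma g^{-1})\subset\g$, so that $\Lambda_{hx}=\Ad(h)\Lambda_x$. For $\Lambda\subset\g$ let
\[
r(\Lambda)=\inf\big(\{1\}\cup\{\norm Y:Y\in\Lambda\setminus\{0\}\}\big),\qquad r(x)=r(\Lambda_x).
\]
Thus $r(x)$ is comparable to the truncated injectivity radius. The \emph{thick parts} are the sets $X_\ep=\{x:r(x)\geq\ep\}$. They are compact when $\Gamma$ is a lattice.
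\item For $1\leq k\leq n$, let $\W_k(x)$ be the set of nonzero products $Y_1\wedge\dots\wedge Y_k$ of \emph{pairwise commuting} elements of $\Lambda_x$.
\item Boldface letters denote algebraic groups over $\R$, and the corresponding Roman letters their real points. Lebesgue measure is written $|\cdot|$.
\end{itemize}

\subsection{Main results}

\begin{theorem}\label{thm:flow}
There is a constant $C$, depending only on $n$, with the following property. For every discrete subgroup $\Gamma<G$, every $\Ad$-unipotent one-parameter subgroup $\{u_t\}$, every $x\in G/\Gamma$ and all $T,\ep>0$,
\[
\big|\{t\in[0,T]:r(u_tx)<\ep\,r(x)\}\big|\leq C\ep^{1/n^3}\,T.
\]
The same bound holds for the proportion of integers $0\leq j<N$ with $r(u^jx)<\ep\,r(x)$, where $u$ is any $\Ad$-unipotent element and $C$ may now depend on $u$. In particular, Conjecture \ref{conj} is true.
\end{theorem}

This is a special case of the following extension of the Kleinbock--Margulis theorem, on which the whole paper rests.

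\begin{theorem}\label{thm:poly}
Let $\phi:\R^d\to\Aut(\g)$ be a map whose matrix entries are polynomials of degree at most $l$, where $l\geq1$. Let $\Gamma<G$ be discrete, $x\in G/\Gamma$, $B\subset\R^d$ a ball and $0<\rho\leq1$. Assume that
\begin{equation}\label{eq:hyp}
\sup_{t\in B}\norm{\phi(t)w}\geq\rho^k\qquad\text{for all $k$ and all }w\in\W_k(x).
\end{equation}
Then for every $\ep>0$,
\[
\big|\{t\in B:r(\phi(t)\Lambda_x)<\ep\rho\}\big|\leq C(n,d,l)\,\ep^{1/(n^2dl)}\,|B|.
\]
\end{theorem}

\begin{remark}
No assumption is made on the torsion, the number of generators or the covolume of $\Gamma$. Condition \eqref{eq:hyp} involves only abelian subalgebras. Abelian obstructions also appear in the rank one results of \cite{BZ}. The theorem says that there are no others in any Lie group.
\end{remark}

A first consequence is that in Ratner's orbit closure theorem it is enough to have finite volume near the orbit. We give $G/\Gamma$ the measure induced by a right Haar measure.

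\begin{theorem}\label{thm:closure}
Let $G$ be connected, $\Gamma<G$ discrete, and $H$ a subgroup generated by $\Ad$-unipotent one-parameter subgroups. Let $x\in G/\Gamma$, and suppose that $\Omega Hx$ has finite measure for some open neighborhood $\Omega$ of $e$. Then $\overline{Hx}$ is the orbit of a closed subgroup $F\supset H$ and carries a finite $F$-invariant measure.
\end{theorem}

We turn to Question \ref{ques}. For groups generated by unipotents we can compute the largest injectivity radius on each orbit, up to a constant. Put
\[
\beta_H(x)=\inf\big(\{1\}\cup\{\norm w^{1/k}:1\leq k\leq n,\ w\in\W_k(x)\text{ is fixed by }H\}\big).
\]

\begin{theorem}\label{thm:depth}
There is $c_n\in(0,1)$, depending only on $n$, such that the following holds. Let $\Gamma<G$ be discrete and let $H$ be generated by $\Ad$-unipotent one-parameter subgroups. Then every orbit $Hx$ contains a point $y$ with $r(y)\geq c_n\beta_H(x)$, and all of its points satisfy $r(y)\leq\sqrt n\,\beta_H(x)$.
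\end{theorem}

Now let $\bs G$ be a connected semisimple $\R$-group. As in \cite{ZZ2}, a connected $\R$-subgroup is \emph{$\R$-isotropic} if its reductive part is an almost direct product of a split torus and a semisimple group without compact factors. A \emph{proper $\R$-quasiparabolic subgroup} is the stabilizer of a real highest weight vector in a nontrivial absolutely irreducible $\R$-representation of $\bs G$.

Once tori are allowed, short closed geodesics have to be taken into account. Write $\sigma(Y)$ for the spectral radius of $\ad Y$, and define the \emph{systole}
\[
\ell(\Gamma)=\inf\big(\{1\}\cup\{\sigma(Y):\exp Y\in\Gamma,\ \sigma(Y)\neq0\}\big).
\]
It is invariant under conjugation of $\Gamma$.

\begin{theorem}\label{thm:alg}
Let $\bs G$ be a connected semisimple $\R$-group and $\bs H$ a connected $\R$-isotropic subgroup. The following are equivalent.
\begin{itemize}
\item[(i)] There is $c>0$ such that for every discrete $\Gamma<G$, every $H$-orbit in $G/\Gamma$ contains a point $y$ with $r(y)\geq c\,\ell(\Gamma)$.
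\item[(ii)] The action of $H$ on $G/\Gamma$ is uniformly non-divergent for every lattice $\Gamma<G$ that preserves an additive lattice in $\g$.
\item[(iii)] $\bs H$ lies in no proper $\R$-quasiparabolic subgroup of $\bs G$.
\end{itemize}
Moreover, \textup{(i)} holds without the factor $\ell(\Gamma)$ if and only if \textup{(iii)} holds and the centralizer of $\bs H$ is finite. In that case one can take $c=c_n$.
\end{theorem}

\begin{remark}
The last assertion, for $H=G$, is the Kazhdan--Margulis theorem. Condition (iii) is the analogue over $\R$ of the condition in \cite[Conjecture 1.4]{ZZ2}. That conjecture concerns one fixed $\Q$-form, whose rank may be smaller than the real rank, and we do not address it here.
\end{remark}

The motivation in \cite{ZZ1} came from totally geodesic submanifolds of arithmetic locally symmetric spaces. In that direction we obtain two results in which the constants do not depend on the space.

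\begin{corollary}\label{cor:geod}
Let $\bs H<\bs G$ be connected semisimple $\R$-groups, where $H$ has no compact factors and has compact centralizer. Let $K<G$ be a maximal compact subgroup. For every torsion-free discrete $\Gamma<G$, the image of every $H^\circ$-orbit in $K\backslash G/\Gamma$ contains a point where the injectivity radius of this manifold is at least a positive constant depending only on $G$ and the metric.
\end{corollary}

\begin{theorem}\label{thm:count}
Let $\bs H<\bs G$ be connected semisimple $\R$-groups, where $H$ has no compact factors and has finite centralizer. Fix Haar measures on $G$ and $H$. There are $C,D>0$ such that for every lattice $\Gamma<G$ and every $T\geq1$, the number of $H^\circ$-orbits in $G/\Gamma$ of volume at most $T$ is at most $C\vol(G/\Gamma)\,T^D$.
\end{theorem}

Finiteness for a fixed arithmetic quotient is the subject of \cite[Theorem 1.5]{ZZ1}. Polynomial isolation estimates, of the kind that underlies Theorem \ref{thm:count}, were proved for congruence quotients in \cite{EMV} and for geometrically finite hyperbolic $3$-manifolds in \cite{MO}.

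\subsection{Proof of Theorem \ref{thm:flow} assuming Theorem \ref{thm:poly}}
If $Y_1,\dots,Y_k\in\Lambda_x$ commute, then all their integer combinations lie in $\Lambda_x$. Minkowski's first theorem therefore gives
\begin{equation}\label{eq:mink1}
r(x)\leq\sqrt n\,\norm w^{1/k}\qquad(w\in\W_k(x)).
\end{equation}
Write $\Ad(u_t)=e^{tD}$, or $\Ad(u)=e^D$, with $D$ a nilpotent derivation of $\g$. The map $\phi(t)=e^{tD}$ takes values in $\Aut(\g)$ and has degree at most $n$. By \eqref{eq:mink1} at $t=0$, it satisfies \eqref{eq:hyp} on $[0,T]$ with $\rho=r(x)/\sqrt n$. This proves the first assertion. The second follows because $r(\phi(j+s)\Lambda_x)\leq C_u\,r(u^jx)$ for $0\leq s\leq1$, where $C_u=\max_{0\leq s\leq1}\norm{e^{sD}}$. Finally, a divergent orbit would have $r(u^jx)\to0$, which the bound excludes. \qed

\subsection{Examples}
\begin{example}
Take $G=\mathrm{SL}_m(\R)\ltimes\R^m$, and let $\Gamma$ be a lattice in the normal subgroup $\R^m$. Theorem \ref{thm:flow} then gives the classical nondivergence of unipotent flows on the space of lattices, with a weaker exponent. Here $\Gamma$ has infinite covolume in $G$.
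\end{example}

\begin{example}
Let $G=\mathrm{SL}_m(\R)$ with $m\geq2$. The upper triangular group, and the image of an irreducible representation of $\mathrm{SL}_2(\R)$, satisfy (iii) and have finite centralizer. So each of their orbits, in any $G/\Gamma$, meets $X_{c_n}$.

The diagonal group $A$ also satisfies (iii). If $\Gamma$ is generated by $\exp Y$ with $0\neq Y\in\Lie(A)$, then $r\leq\norm Y$ on the whole orbit $A\Gamma/\Gamma$, while $\ell(\Gamma)$ is comparable to $\norm Y$ for small $Y$. Hence the linear dependence on the systole in (i) is optimal.
\end{example}

\subsection{Overview of the proof strategy}
The method of \cite{KM} studies the covolumes of all sublattices of a lattice. For most times it produces a flag of sublattices of moderate covolume which cannot be refined by a sublattice of small covolume. A very short vector is then impossible, since it could be adjoined to a member of the flag.

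The set $\Lambda_x$ is not a lattice, and the span of several of its elements usually has no covolume. We therefore run the method on abelian subalgebras only. The difficulty is that a short vector can be adjoined to the top member $V$ of the flag only if it commutes with $V$. We force this by choosing the threshold for ``small covolume'' as a power of the allowed error. With that choice, Minkowski's second theorem shows that $V$ is spanned by vectors in a Zassenhaus neighborhood. The \emph{shortest} vector of $\Lambda_x$ commutes with all such vectors, by the commutator argument familiar from the proofs of the theorems of Jordan and Bieberbach.

For Theorem \ref{thm:alg} we use a maximal split solvable subgroup $SU$ of $H$, with $S$ a torus and $U$ unipotent. Theorem \ref{thm:depth} reduces the problem to making $\beta_U$ large by an element of $S$. We show that the subalgebras which nearly realize $\beta_U$ lie in one unipotent subalgebra, and expand all of them at once. This adapts the pushing-out argument of \cite{KaM} and of Margulis and Tomanov--Weiss \cite{TW}, with covolumes in place of lengths.

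\subsection{Outline of the paper}
Section \ref{sec:prelim} collects the tools. Theorem \ref{thm:poly} is proved in Section \ref{sec:poly}, and Theorems \ref{thm:closure} and \ref{thm:depth} in Section \ref{sec:unip}. Section \ref{sec:lin} contains the facts on algebraic groups needed for Theorem \ref{thm:alg}, which is proved in Section \ref{sec:alg}. Section \ref{sec:count} proves Corollary \ref{cor:geod} and Theorem \ref{thm:count}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Short vectors}
Call $\Lambda\subset\g$ a \emph{logarithmic set} if $\Lambda=\exp^{-1}(\Delta)$ for a discrete subgroup $\Delta$ of $\widetilde G$. Each $\Lambda_x$ is such a set. Automorphisms of $\g$ lift to $\widetilde G$, so they take logarithmic sets to logarithmic sets.

A logarithmic set is closed and has only finitely many points of norm at most $3$. In particular $r(\Lambda)>0$. Its intersection with an abelian subalgebra $V$ is a discrete additive subgroup of $V$.

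The next lemma is a form of the Zassenhaus lemma (see \cite{KaM}). We include the proof because we need its first assertion.

\begin{lemma}\label{lem:zass}
Let $\Lambda$ be a logarithmic set, and let $Y_1,\dots,Y_m$ be its nonzero elements of norm at most $1$, in order of nondecreasing norm. Then $Y_1$ commutes with every $Y_i$, and the $Y_i$ span a nilpotent subalgebra.
\end{lemma}

\begin{proof}
Let $\mathfrak n_j$ be the span of $Y_1,\dots,Y_j$, with $\mathfrak n_0=0$. Both assertions follow if $[Y_i,\mathfrak n_j]\subset\mathfrak n_{j-1}$ for all $i,j$. We prove this by induction on $j$. We may thus assume that every $\ad Y_i$ preserves $\mathfrak n_{j-1}$.

By \eqref{eq:comm},
\[
\exp(e^{\ad Y_i}Y_j)=\exp Z\exp Y_j
\]
with $Z\in\Lambda$ and $\norm Z<\norm{Y_j}$. So $Z\in\{0,Y_1,\dots,Y_{j-1}\}$. In the Baker--Campbell--Hausdorff series for the right side, every term other than $Y_j$ lies in $\mathfrak n_{j-1}$. By injectivity of $\exp$ we get $(e^{\ad Y_i}-1)Y_j\in\mathfrak n_{j-1}$. Now apply the power series $z/(e^z-1)$ at $z=\ad Y_i$, which converges since $\norm{\ad Y_i}\leq1$. This gives $[Y_i,Y_j]\in\mathfrak n_{j-1}$.
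\end{proof}

We use Minkowski's second theorem in the following form.

\begin{lemma}\label{lem:mink2}
Suppose that a Euclidean lattice of rank $1\leq k\leq n$ has covolume at most $s^k$ and has no nonzero vector shorter than $\delta s$, where $0<\delta\leq1$. Then it contains $k$ independent vectors of norm at most $n^{n/2}\delta^{1-n}s$.
\end{lemma}

\begin{proof}
The product of the successive minima is at most $k^{k/2}s^k$, and each of the first $k-1$ is at least $\delta s$.
\end{proof}

\begin{lemma}\label{lem:closed}
The set $\W_k(x)$ is closed in $\bigwedge^k\g$.
\end{lemma}

\begin{proof}
Let $w_j\in\W_k(x)$ converge to $w$. By \eqref{eq:mink1}, $w\neq0$. Each $w_j$ is the wedge of a basis of a rank $k$ lattice contained in $\Lambda_x$ and in an abelian subalgebra. These lattices have bounded covolume and minimum at least $r(x)$, so they have uniformly bounded bases, which we may choose with wedge $w_j$. A subsequence of these bases converges to commuting elements of $\Lambda_x$ with wedge $w$.
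\end{proof}

\subsection{Good functions and marked points}
A continuous function $f$ on $\R^d$ is \emph{$(C,\alpha)$-good} if for every ball $B$ and every $\delta>0$,
\[
\big|\{t\in B:|f(t)|<\delta\sup\nolimits_B|f|\}\big|\leq C\delta^\alpha|B|.
\]
Polynomials of degree at most $m$ are $(C(d,m),1/(dm))$-good; see \cite{BKM}. Applying this to the squared norm shows that the Euclidean norm of a polynomial map of degree at most $m$ is also $(C'(d,m),1/(dm))$-good.

Let $\mathcal P$ be a partially ordered set, and let $(\psi_V)_{V\in\mathcal P}$ be nonnegative functions on $\R^d$. A point $t$ is \emph{$\delta$-marked} if there is a chain $\mathcal C\subset\mathcal P$, possibly empty, such that
\begin{itemize}
\item $\delta\leq\psi_V(t)\leq1$ for all $V\in\mathcal C$;
\item $\psi_V(t)\geq1$ for all $V\notin\mathcal C$ that are comparable with every member of $\mathcal C$.
\end{itemize}

\begin{theorem}[{\cite[Theorem 4.1]{KM}}]\label{thm:KM}
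Suppose that $\mathcal P$ is finite and that its chains have at most $n$ elements. Let $B\subset\R^d$ be a ball. Suppose that each $\psi_V$ is $(C,\alpha)$-good on $\R^d$ and that $\sup_B\psi_V\geq1$. Then for $0<\delta\leq1$, the points of $B$ that are not $\delta$-marked form a set of measure at most $C'\delta^\alpha|B|$, where $C'$ depends only on $C$, $n$ and $d$.
\end{theorem}

\section{Proof of Theorem \ref{thm:poly}}\label{sec:poly}

Write $\Lambda=\Lambda_x$, and set
\[
\delta=\sqrt n\,\ep^{1/n},\qquad s=n^{-n/2}\delta^{n-1}\rho .
\]
We may assume that $\delta\leq1$, since otherwise the assertion is trivial for large $C$. These choices give
\begin{equation}\label{eq:param}
\delta s=\ep\rho\leq1,\qquad s\leq\rho,\qquad n^{n/2}\delta^{1-n}s\leq1 .
\end{equation}

Let $\Lambda_B$ be the set of $Y\in\Lambda$ such that $\norm{\phi(t)Y}\leq1$ for some $t\in\overline B$. This set is finite. Indeed, there are finitely many points $t_j$ such that every $t\in\overline B$ satisfies $\norm{\phi(t_j)\phi(t)^{-1}}\leq2$ for some $j$, and each $\phi(t_j)\Lambda$ has finitely many points of norm at most $2$.

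Let $\mathcal P$ be the finite set of nonzero abelian subalgebras spanned by subsets of $\Lambda_B$, ordered by inclusion. For $V\in\mathcal P$ let $w_V\in\W_{\dim V}(x)$ be the wedge of a basis of the lattice $\Lambda\cap V$. With the weighting by rank introduced in \cite{Kl}, put
\[
\psi_V(t)=s^{-\dim V}\norm{\phi(t)w_V},
\]
and put $\psi_0=1$ for the zero subspace. The functions $\psi_V$ are $(C,1/(ndl))$-good with $C=C(n,d,l)$. By \eqref{eq:hyp} and $s\leq\rho$, we have $\sup_B\psi_V\geq1$. Theorem \ref{thm:KM} shows that the unmarked points have measure at most $C(n,d,l)\ep^{1/(n^2dl)}|B|$. It remains to prove the following.

\begin{proposition}
If $t\in B$ is $\delta$-marked, then $r(\phi(t)\Lambda)\geq\delta s$.
\end{proposition}

\begin{proof}
Let $V_1\subsetneq\dots\subsetneq V_m$ be the chain attached to $t$, and let $V_0=0$. Write $\norm Y_t=\norm{\phi(t)Y}$.

Suppose that $Y\in\Lambda_B\setminus V_i$, and that $V=V_i+\R Y$ is abelian and comparable with every member of the chain. Then $V\in\mathcal P$, and $\psi_V(t)\geq\delta$ whether or not $V$ belongs to the chain. Since $w_{V_i}\wedge Y$ is a nonzero integer multiple of $w_V$,
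\begin{equation}\label{eq:adjoin}
\delta\leq\psi_V(t)\leq\psi_{V_i}(t)\,\frac{\norm Y_t}{s}\leq\frac{\norm Y_t}{s}.
\end{equation}

First consider a nonzero $Y\in\Lambda\cap V_m$. If $\norm Y_t<\delta s$, then $Y\in\Lambda_B$. Choose $i$ with $Y\in V_{i+1}\setminus V_i$. The space $V_i+\R Y$ lies between $V_i$ and $V_{i+1}$, so \eqref{eq:adjoin} applies and gives a contradiction. Thus the lattice $\phi(t)(\Lambda\cap V_m)$ has no nonzero vector shorter than $\delta s$. Its covolume is at most $s^{\dim V_m}$. By Lemma \ref{lem:mink2} and \eqref{eq:param}, $V_m$ is spanned by elements $Y'\in\Lambda$ with $\norm{Y'}_t\leq1$.

Now suppose that $r(\phi(t)\Lambda)<\delta s$, and let $Y\in\Lambda\setminus\{0\}$ minimize $\norm Y_t$. Then $Y\in\Lambda_B$, and $Y\notin V_m$ by the previous paragraph. Lemma \ref{lem:zass}, applied to the logarithmic set $\phi(t)\Lambda$, shows that $Y$ commutes with every $Y'\in\Lambda$ with $\norm{Y'}_t\leq1$. Hence $V_m+\R Y$ is abelian. It contains the whole chain, so \eqref{eq:adjoin} gives $\norm Y_t\geq\delta s$. This is a contradiction.
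\end{proof}

\section{Subgroups generated by unipotent flows}\label{sec:unip}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
An $H$-fixed element of $\W_k(x)$ belongs to $\W_k(y)$ for all $y\in Hx$. So the upper bound follows from \eqref{eq:mink1}.

For the lower bound, consider the infinitesimal generators of the given one-parameter subgroups. Choose $N_1,\dots,N_n$, each either zero or one of these generators, with the same linear span as all of them. Put
\[
\phi(t)=\Ad\big(\exp(t_1N_1)\cdots\exp(t_nN_n)\big).
\]
This is a polynomial map of degree at most $n^2$. If $\phi(t)w$ is bounded on $\R^n$, then it is constant, and so $w$ is fixed by $H$.

Let $\rho=\beta_H(x)/2$, which is positive by \eqref{eq:mink1}. We claim that \eqref{eq:hyp} holds for some ball $B$ centered at $0$. If not, then for some $k$ there are $w_j\in\W_k(x)$ such that $\norm{\phi(t)w_j}<\rho^k$ whenever $|t|\leq j$. By Lemma \ref{lem:closed}, a subsequence converges to some $w\in\W_k(x)$ with $\norm{\phi(t)w}\leq\rho^k$ for all $t$. Then $w$ is $H$-fixed and $\norm w^{1/k}<\beta_H(x)$, which is impossible.

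Now apply Theorem \ref{thm:poly}, with $\ep$ depending only on $n$ and so small that the exceptional set is not all of $B$.
\end{proof}

For Theorem \ref{thm:closure} we recall what is known for a connected Lie group $G$ and an arbitrary discrete subgroup $\Gamma$. Let $\mathcal H$ be the collection of proper closed connected subgroups $F$ such that $F\cap\Gamma$ is a lattice in $F$ and $\Ad(F\cap\Gamma)$ is Zariski dense in $\Ad(F)$. For an $\Ad$-unipotent one-parameter subgroup $U=\{u_t\}$, let $\mathcal S(U)$ be the set of points $g\Gamma$ such that $g^{-1}Ug\subset F$ for some $F\in\mathcal H$.
\begin{itemize}
\item[(a)] The collection $\mathcal H$ is countable \cite[\S2]{DM93}.
\item[(b)] If $\Gamma$ is not a lattice, every $U$-invariant probability measure on $G/\Gamma$ gives full measure to $\mathcal S(U)$. This is Ratner's measure classification \cite{R91a}, combined with the description of $\mathcal S(U)$ in \cite[\S2]{DM93}.
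\item[(c)] If $x\notin\mathcal S(U)$, there is an open set $O\supset\mathcal S(U)$ such that $|\{t\in[0,T]:u_tx\in O\}|\leq T/2$ for all $T>0$ \cite[Theorem 1]{DM93}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:closure}]
We may assume that $x=e\Gamma$. By \cite{R91b} we may also assume that $\Gamma$ is not a lattice.

For each $\ep>0$ the set $Hx\cap X_\ep$ is relatively compact. Otherwise $\Omega Hx$ would contain infinitely many disjoint embedded balls of the same positive measure.

Let $U=\{u_t\}\subset H$ be $\Ad$-unipotent. By Theorem \ref{thm:flow} and the previous paragraph, the measures $T^{-1}\int_0^T\delta_{u_tx}\,dt$ form a tight family. Any limit as $T\to\infty$ is a $U$-invariant probability measure. By (b) and (c), $x\in\mathcal S(U)$. Since $\mathcal H$ is invariant under conjugation by $\Gamma$, the group $U$ is contained in a member of $\mathcal H$.

The group $\Ad(H)$ is the identity component of a real algebraic group, so its maximal unipotent subgroups are conjugate. Hence there is a subalgebra $\mathfrak n\subset\Lie(H)$ whose $H$-conjugates consist of, and exhaust, the $\ad_\g$-nilpotent elements of $\Lie(H)$. The connected analytic manifold $H\times\mathfrak n$ is thus the union of the analytic subsets
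\[
\{(h,N):\Ad(h)N\in\Lie(F)\},\qquad F\in\mathcal H.
\]
By (a), one of them is the whole manifold. For this $F$ we have $H\subset F$. The orbit $Fx$ is closed and has finite volume, and Ratner's theorem \cite{R91b} for $F/(F\cap\Gamma)$ completes the proof.
\end{proof}

\section{Some lemmas on algebraic groups}\label{sec:lin}

From now on $\bs G$ is a connected semisimple $\R$-group. A subalgebra of $\g$ is called \emph{unipotent} if it consists of nilpotent elements. For $\zeta$ in the Lie algebra of a split torus, $\g^+(\zeta)$ denotes the sum of the eigenspaces of $\ad\zeta$ with positive eigenvalue.

\begin{lemma}\label{lem:BT}
Let $\bs M<\bs G$ be a connected reductive $\R$-subgroup, and let $\bs A$ be a maximal split torus of its centralizer.
\begin{itemize}
\item[(1)] If $\mathfrak v$ is an $M$-invariant unipotent subalgebra, there is $\xi\in\Lie(A)$ such that every nonzero vector of $\bigwedge^k\mathfrak v$, $k\geq1$, has a nonzero component of positive $\xi$-weight.
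\item[(2)] If $\bs A$ is trivial, then $M$ centralizes every abelian subalgebra that it normalizes.
\end{itemize}
\end{lemma}

\begin{proof}
(1) By \cite[\S3]{BT71}, there is a parabolic $\R$-subgroup that contains $\bs M$ and whose nilradical contains $\mathfrak v$. Being reductive, $\bs M$ lies in one of its Levi $\R$-subgroups. Hence $\mathfrak v\subset\g^+(\zeta)$ for some $\zeta$ tangent to a split torus of the reductive group $\bs Z=\mathrm Z_{\bs G}(\bs M)^\circ$.

Write $\zeta=\Ad(z)\zeta_0$ with $z\in Z$ and $\zeta_0\in\Lie(A)$. Let $Q<Z$ be the parabolic subgroup given by the nonnegative eigenvalues of $\ad\zeta_0$. It preserves $\g^+(\zeta_0)$. The Weyl translates of the open Bruhat cell cover $Z/Q$. So $z\in v\omega Q$, where $\omega\in Z$ normalizes $A$, and where $\xi=\Ad(\omega)\zeta_0$ and $v$ satisfy
\[
\exp(t\xi)\,v\exp(-t\xi)\to e\qquad(t\to+\infty).
\]
Thus $\mathfrak v\subset\Ad(v)\g^+(\xi)$. It follows that $\norm{\exp(t\xi)w}\to\infty$ for every nonzero $w\in\bigwedge^k\mathfrak v$, which is the assertion.

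(2) Let $V$ be abelian and $M$-invariant. The nilpotent parts of its elements form an $M$-invariant unipotent subalgebra, which is zero by (1). So $V$ consists of commuting semisimple elements. The connected group $\bs M$ permutes the finitely many weights of $V$ on $\g_{\mathbb C}$, and hence fixes each of them. These weights separate the points of $V$, so $M$ centralizes $V$.
\end{proof}

For the rest of this section, $\bs H$ is a connected $\R$-isotropic subgroup satisfying condition (iii) of Theorem \ref{thm:alg}. Let $\bs S\bs U$ be a maximal connected split solvable subgroup of $\bs H$, with $\bs S$ a split torus and $\bs U$ unipotent. The quotient $H/SU$ is compact, and $\bs H$ is generated by split tori and unipotent subgroups. Therefore, in any real representation of $\bs G$, a vector fixed by $SU$ has bounded $H$-orbit, and so is fixed by $H$.

Let $\bs L$ be the identity component of the \emph{observable hull} of $\bs H$, that is, of the group fixing all $H$-fixed vectors in all real representations of $\bs G$. We use Sukhanov's theorem \cite{Su}, in the version over $\R$ given in \cite[Theorem B]{BaT}: the identity component of an observable $\R$-subgroup is either reductive or contained in a proper $\R$-quasiparabolic subgroup. By (iii), $\bs L$ is reductive. Write it as an almost direct product $\bs L=\bs A\bs M$, where $\bs A$ is the maximal central split torus, and $\bs M$ is connected and has no nontrivial $\R$-characters.

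\begin{lemma}\label{lem:hull}
The torus $\bs A$ is a maximal split torus of $\mathrm Z_{\bs G}(\bs M)$, and $\bs S$ maps onto $\bs L/\bs M$.
\end{lemma}

\begin{proof}
A larger split torus of the centralizer would have a nontrivial cocharacter $\lambda$ orthogonal to $\bs A$ for the Killing form. The group $\bs L$ centralizes $\lambda$, so it lies in the associated parabolic subgroup. A positive multiple of the Killing dual of $\lambda$ is a dominant $\R$-character of this parabolic subgroup, and is the weight of a real highest weight vector \cite[\S12]{BT65}. This character is trivial on $\bs A$ and on $\bs M$, contradicting (iii).

If $\bs S\to\bs L/\bs M$ is not onto, some nontrivial $\R$-character of $\bs L$ is trivial on $\bs S\bs U$. Its kernel is a reductive $\R$-subgroup of $\bs G$, hence the stabilizer of a vector in a real representation. This vector is fixed by $H$ and not by $\bs L$, which is impossible.
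\end{proof}

Let $E$ be the space of $U$-fixed vectors in $\bigoplus_{k\geq1}\bigwedge^k\g$, and let $\Psi$ be the set of weights of $\bs S$ on $E$. Let $\Psi_0\subset\Psi$ consist of the weights lying in the largest linear subspace of the convex cone spanned by $\Psi$. Then there are positive integers $m_\chi$ with $\sum_{\chi\in\Psi_0}m_\chi\chi=0$. There is also $\xi_0\in\Lie(S)$ with
\[
\chi(\xi_0)=0\quad(\chi\in\Psi_0),\qquad\chi(\xi_0)>0\quad(\chi\in\Psi\setminus\Psi_0).
\]
Let $E_0\subset E$ be the sum of the weight spaces with weights in $\Psi_0$. The tensor product argument in the next lemma is taken from Weiss \cite{We}.

\begin{lemma}\label{lem:E0}
The group $M$ fixes $E_0$ pointwise.
\end{lemma}

\begin{proof}
For each $\chi\in\Psi_0$ choose any nonzero $v_\chi\in E$ of weight $\chi$. The tensor $\bigotimes_\chi v_\chi^{\otimes m_\chi}$ is fixed by $SU$, hence by $\bs L$. So $\bs L$ preserves each line $\R v_\chi$, and acts on it by an $\R$-character. Such a character is trivial on $\bs M$.
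\end{proof}

\begin{proposition}\label{prop:expand}
There is a finite set $\mathcal F\subset S^\circ$ with the following property. For every $U$-invariant unipotent subalgebra $\mathfrak v$, some $a\in\mathcal F$ satisfies
\[
\norm{aw}\geq2^k\norm w
\]
for all $k\geq1$ and all $U$-fixed decomposable vectors $w\in\bigwedge^k\mathfrak v$.
\end{proposition}

\begin{proof}
Fix $\mathfrak v$. Let $\mathfrak v_0\subset\mathfrak v$ be the subalgebra generated by the subspaces of $\mathfrak v$ whose Pl\"ucker vectors lie in $E_0$. By Lemma \ref{lem:E0} it is $M$-invariant. Lemmas \ref{lem:hull} and \ref{lem:BT}(1), applied to $\mathfrak v_0$, provide an element $\xi\in\Lie(A)$. By Lemma \ref{lem:hull} there is $\xi'\in\Lie(S)$ with $\xi'-\xi\in\Lie(M)$.

Choose $N$ so large that $\xi''=\xi'+N\xi_0$ is positive on $\Psi\setminus\Psi_0$. Then every nonzero $U$-fixed decomposable $w\in\bigwedge^k\mathfrak v$ has a nonzero component of positive $\xi''$-weight. This is clear if $w\notin E_0$. If $w\in E_0$, then $w\in\bigwedge^k\mathfrak v_0$, and $\xi''$ acts on $E_0$ as $\xi$ does.

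The unit vectors $w$ under consideration form a compact set. So for large $t$, the element $a=\exp(t\xi'')$ satisfies $\norm{aw}>2^k$ for all of them.

Finally, the set of all $\mathfrak v$ is compact in the union of the Grassmannians of $\g$, and so is the set of all pairs $(\mathfrak v,w)$ with $w$ a unit vector as above. Hence the strict inequality for a given $a$ is an open condition on $\mathfrak v$, and finitely many elements $a$ suffice.
\end{proof}

\section{Proof of Theorem \ref{thm:alg}}\label{sec:alg}

\begin{proof}[Proof of \textup{(iii)}$\implies$\textup{(i)}]
We keep the notation of Section \ref{sec:lin}. We may assume that $\ell(\Gamma)>0$. Put
\[
R=2\max\big(\{1\}\cup\{\norm{\Ad a^{-1}}:a\in\mathcal F\}\big),\qquad c'=n^{-n/2}R^{-n}c_n^{\,n-1}.
\]
We claim that
\begin{equation}\label{eq:double}
\beta_U(x)<c'\ell(\Gamma)\quad\Longrightarrow\quad\beta_U(ax)\geq2\beta_U(x)\ \text{ for some }a\in\mathcal F.
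\end{equation}
Since $\beta_U(x)>0$, repeated use of \eqref{eq:double} gives $a\in S^\circ$ with $\beta_U(ax)\geq c'\ell(\Gamma)$. Theorem \ref{thm:depth} for the group $U$ then proves (i) with $c=c_nc'$.

To prove the claim, write $\beta=\beta_U(x)$. By Theorem \ref{thm:depth} there is $y\in Ux$ with $r(y)\geq c_n\beta$. Call a $U$-fixed vector $w\in\W_k(x)$ \emph{small} if $\norm w\leq(R\beta)^k$. Such a vector also lies in $\W_k(y)$. Apply Lemma \ref{lem:mink2} with $s=R\beta$ and $\delta=c_n/R$. It shows that the subspace represented by $w$ is spanned by elements $Y\in\Lambda_y$ with
\[
\sigma(Y)\leq\norm Y\leq\beta/c'<\ell(\Gamma)\leq1 .
\]
By the definition of $\ell(\Gamma)$, these elements are nilpotent.

Let $\mathfrak v$ be the subalgebra generated by the subspaces represented by all small vectors. It is $U$-invariant. It is nilpotent by Lemma \ref{lem:zass}, and it is generated by nilpotent elements. By Lie's theorem it is unipotent.

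Let $a\in\mathcal F$ be given by Proposition \ref{prop:expand}, and let $w\in\W_k(x)$ be $U$-fixed. If $w$ is small, then $\norm{aw}\geq2^k\norm w\geq(2\beta)^k$. If it is not, then $\norm{aw}\geq(2/R)^k\norm w\geq(2\beta)^k$. As $a$ normalizes $U$, the vectors $aw$ are all the $U$-fixed elements of $\W_k(ax)$. Since $2\beta\leq1$, this proves \eqref{eq:double}.
\end{proof}

\begin{proof}[Proof of \textup{(i)}$\implies$\textup{(ii)}]
Let $\exp Y\in\Gamma$. The characteristic polynomial of $e^{\ad Y}$ has integer coefficients. If $\sigma(Y)$ is small enough in terms of $n$, this polynomial must be $(z-1)^n$, and then $\sigma(Y)=0$. So $\ell(\Gamma)>0$, and the compact set $X_{c\,\ell(\Gamma)}$ meets all orbits.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}$\implies$\textup{(iii)}]
The adjoint group of $\bs G$ has a $\Q$-form whose $\Q$-rank equals its $\R$-rank; see \cite[\S9.1]{Mo}. Let $\Gamma<G$ be the preimage of an arithmetic subgroup. Every parabolic $\R$-subgroup is then conjugate to one defined over $\Q$, all of whose $\R$-characters are defined over $\Q$.

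Suppose that (iii) fails. Conjugate $H$, and replace the highest weight by a suitable multiple. By \cite[\S12]{BT65}, we may then assume that $H$ fixes a rational highest weight vector $v$ in a nontrivial $\Q$-representation of the adjoint group. We conclude as in \cite[\S1.1]{ZZ2}. Choose $g_j\in G$ with $g_jv=v/j$. Then $hg_jv=v/j$ for all $h\in H$, whereas $\Gamma v$ is bounded away from $0$. So the orbits $Hg_j\Gamma/\Gamma$ eventually avoid any given compact set.
\end{proof}

\begin{proof}[Proof of the last assertion]
Suppose that (iii) holds and that the centralizer of $\bs H$ is finite. Then $\bs A$ is trivial, and $\bs M=\bs L$ has finite centralizer. By Lemma \ref{lem:BT}(2), $M$ normalizes no nonzero abelian subalgebra. By Lemma \ref{lem:E0}, the compact set of $U$-fixed unit Pl\"ucker vectors of abelian subalgebras is disjoint from $E_0$. Hence $\exp(t\xi_0)$ sends this set uniformly to infinity as $t\to\infty$. By \eqref{eq:mink1}, for any $\Gamma$ and any $x$ we get $\beta_U(\exp(t\xi_0)x)=1$ when $t$ is large. Theorem \ref{thm:depth} now gives a point of $H^\circ x$ in $X_{c_n}$.

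Conversely, (i) without the factor $\ell(\Gamma)$ implies (i), and hence (iii). If the centralizer is infinite, it contains a closed one-parameter subgroup $\exp(\R Y)$ with $Y\neq0$. There are arbitrarily small $\ep>0$ for which $\Gamma=\exp(\Z\ep Y)$ is discrete, and $r\leq\ep\norm Y$ on all of $H\Gamma/\Gamma$.
\end{proof}

\section{Totally geodesic submanifolds and closed orbits}\label{sec:count}

In this section $\bs H$ is semisimple without compact factors. We write $H$ for the identity component of its group of real points, which is generated by unipotent one-parameter subgroups.

\begin{proof}[Proof of Corollary \ref{cor:geod}]
Let $w\in\W_k(x)$ be $H$-fixed, and let $V$ be the abelian subalgebra it represents. By Lemma \ref{lem:BT}(2), $V$ lies in the Lie algebra of the compact centralizer of $H$. Since $\Gamma$ is discrete and torsion-free, $\exp Y=e$ for all $Y\in\Lambda_x\cap V$. So the nonzero elements of $\Lambda_x\cap V$ have norm at least $1$, and Minkowski's first theorem gives $\beta_H(x)\geq1/\sqrt n$. By Theorem \ref{thm:depth}, some $y\in Hx$ has $r(y)\geq c_n/\sqrt n$.

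Suppose that an element $\gamma\neq e$ of the stabilizer of $y$ moves the base point of $K\backslash G$ by at most $\ep$. The powers $\gamma^j$ with $0\leq j\leq1/\ep$ are distinct, lie in a fixed compact set, and are uniformly separated. This bounds $\ep$ from below.
\end{proof}

Assume now that $H$ has finite centralizer. Write $\g=\Lie(H)\oplus\mathfrak r$ with $\mathfrak r$ an $H$-invariant subspace. It contains no nonzero $H$-fixed vector. All constants below depend only on $G$, $H$ and the choices of norm, complement and Haar measures.

\begin{proposition}\label{prop:isol}
There are $c,D_0>0$ such that the following holds for every discrete $\Gamma<G$. Let $\mathcal O,\mathcal O'\subset G/\Gamma$ be $H$-orbits of volume at most $T$, where $T\geq1$. If $y_0\in\mathcal O\cap X_{c_n}$ and $\exp(w_0)y_0\in\mathcal O'$ with $0\neq w_0\in\mathfrak r$, then $\norm{w_0}\geq cT^{-D_0}$.
\end{proposition}

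\begin{proof}
Let $a_t=\exp(t\xi)$, with $\xi$ regular in the Lie algebra of a maximal split torus of $H$. Let $U^+$ and $U^-$ be the expanded and the contracted horospherical subgroups of $H$. Let $u^\pm$ be the exponentials of independent uniform random points in the unit balls of $\Lie(U^\pm)$, and put $h=u^-a_tu^+$ for $t\geq0$.

We first recall an argument of Shah \cite{Sh}. In a representation of $H$, the span of the values of $u^+w$, for $w\neq0$, is $U^+$-invariant. It therefore contains a nonzero $U^+$-fixed vector. The $\xi$-weights of such a vector are nonnegative, and they are positive if there are no $H$-fixed vectors. By compactness of the unit sphere, there are $c_1,\kappa>0$ such that
\[
\sup_{u^+}\norm{a_tu^+w}\geq c_1\norm w\quad\big(w\in\textstyle\bigwedge^k\g\big),\qquad
\displaystyle\sup_{u^+}\norm{a_tu^+w}\geq c_1e^{\kappa t}\norm w\quad(w\in\mathfrak r).
\]
The same holds with $a_{-t}$ and $u^-$. Apply Theorem \ref{thm:poly} using the first bound, and the goodness of polynomials using the second. Since $u^\pm$ are bounded, we obtain $C_1,\alpha>0$ such that for all $\theta>0$, $y\in G/\Gamma$ and $w\in\mathfrak r$,
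\begin{align}
\Pr\big(r(hy)<\theta\,r(y)\big)&\leq C_1\theta^\alpha,\label{eq:p1}\\
\Pr\big(\norm{h^{\pm1}w}<\theta e^{\kappa t}\norm w\big)&\leq C_1\theta^\alpha.\label{eq:p2}
\end{align}
Fix $\theta\in(0,1)$ with $C_1\theta^\alpha\leq1/4$, and put $\ep=\theta c_n/2$. Fix $\eta_0>0$ and a small neighborhood $\Omega$ of $e$ in $H$ such that
\[
(g,w)\mapsto g\exp(w)y\qquad(g\in\Omega,\ w\in\mathfrak r,\ \norm w\leq\eta_0)
\]
is injective whenever $r(y)\geq\ep$, and such that $\norm{\Ad g^{\pm1}}\leq2$ on $\Omega$.

Consider the pairs $(y,w)\in\mathcal O\times\mathfrak r$ with $\exp(w)y\in\mathcal O'$ and $\norm w\leq\eta_0$. Give them the measure $m$ that is the volume in $y$ and the counting measure in $w$. The diagonal action of $H$ preserves $m$ wherever it is defined. Put $\eta=\norm{w_0}$, which we may assume to be small, and consider the sets of pairs
\[
\mathcal A=\Omega\cdot(y_0,w_0),\qquad\mathcal B=\{(y,w):r(y)\geq\ep,\ \theta\eta/2\leq\norm w\leq\eta_0\}.
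\]
We have $m(\mathcal A)=\vol(\Omega)$. For fixed $y\in X_\ep$, the sets $\Omega\exp(w)y\subset\mathcal O'$ are disjoint and each has volume $\vol(\Omega)$. Hence $m(\mathcal B)\leq T^2/\vol(\Omega)$.

There are $C_2,\lambda>0$ with $\norm{\Ad h}\leq C_2e^{\lambda t}$. Choose $t\geq0$ so that $2C_2e^{\lambda t}\eta=\eta_0$. By \eqref{eq:p1} and \eqref{eq:p2}, each point of $\mathcal A$ is sent into $\mathcal B$ by $h$ with probability at least $1/2$. In the other direction, if $h^{-1}$ sends $(y,w)\in\mathcal B$ into $\mathcal A$, then $\norm{h^{-1}w}\leq2\eta\leq4\theta^{-1}\norm w$. By \eqref{eq:p2}, this has probability at most $C_3e^{-\kappa\alpha t}$. Therefore
\[
\tfrac12m(\mathcal A)\leq\mathbb E\,m(\mathcal A\cap h^{-1}\mathcal B)=\mathbb E\,m(h\mathcal A\cap\mathcal B)\leq C_3e^{-\kappa\alpha t}m(\mathcal B).
\]
So $e^{\kappa\alpha t}\leq C_4T^2$, which is the assertion with $D_0=2\lambda/(\kappa\alpha)$.
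\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By Lemma \ref{lem:BT}(2) we have $\beta_H=1$ everywhere. By Theorem \ref{thm:depth} we can choose a point of $X_{c_n}$ on each orbit of volume at most $T$.

Suppose that two of these points satisfy $y'=gy$ with $g$ close to $e$. Write $g=h\exp(w)$ with $h\in H$ and $w\in\mathfrak r$, where $\norm w$ is at most a constant times the distance from $g$ to $e$. The two orbits are different, so $w\neq0$. Proposition \ref{prop:isol} gives $\norm w\geq cT^{-D_0}$.

Hence the chosen points are the centers of disjoint embedded balls of radius $c''T^{-D_0}$, for some $c''>0$ independent of $\Gamma$. Comparing volumes proves the theorem with $D=nD_0$.
\end{proof}

\end{document}
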